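\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\M}{\mathrm M}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\trans}{\mathrm{trans}}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
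\newenvironment{psm}{\left(\begin{smallmatrix}}{\end{smallmatrix}\right)}

\title{Modularity of symmetric Fourier--Jacobi series\\ of length linear in the weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider Hermitian Jacobi forms of weight $k$, one for each index of trace at most $N$, whose Fourier coefficients satisfy a finite list of symmetry relations. We show that they are the first Fourier--Jacobi coefficients of a unique Hermitian modular form as soon as $N\ge C(k+1)$. This holds over every CM field, in every degree and cogenus, and also for Hilbert--Siegel modular forms. The constant $C$ does not depend on the arithmetic type, and the order in $k$ is optimal. The convergence theorems of Bruinier--Raum, Xia and Raum are the limiting case $N=\infty$. As an application, we bound the data needed to derive the modular relations between special cycles on unitary Shimura varieties.
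\end{abstract}

\section{Introduction}

The Fourier--Jacobi coefficients of a Siegel or Hermitian modular form are Jacobi forms, tied to each other by a symmetry of the ordinary Fourier coefficients. Beginning with Aoki \cite{Ao} and Ibukiyama--Poor--Yuen \cite{IPY}, it was found that these two properties characterize modular forms among formal series, without any growth condition. Bruinier--Raum \cite{BR,BRc} proved this for Siegel modular forms of arbitrary degree and type; see \cite{AIP,BR24,Fa,Fl,Po24} for other groups and other approaches. Xia \cite{Xia} obtained the Hermitian analogue over the five norm-Euclidean imaginary quadratic fields. Recently, Pollack \cite{Po26} treated cogenus one on tube domains, and Raum \cite{Ra26} settled the Hermitian case for all CM fields, cogenera and types. Combined with the work of Zhang \cite{Zh} and Liu \cite{Liu}, such theorems yield Kudla's modularity conjecture \cite{Ku} for special cycles.

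All these results take infinitely many Jacobi forms as their input, and we ask how many are really needed. For a fixed weight and type, the convergence theorems and the vanishing bounds behind them imply that some finite number is enough. This underlies the algorithms in \cite{Ra15,BR}. However, apart from special cases of degree two in which the ring of modular forms is known, these arguments do not bound that number. We prove a bound of the same shape as the Sturm bound: it is linear in the weight and independent of the type.

\subsection{The modularity result}
Let $F$ be a totally real field and let $E$ be a CM quadratic extension of $F$. We also allow $E=F$, which gives Hilbert--Siegel modular forms. Let $1\le l\le g-1$. A form in the space $\M_k^{(g)}(\rho)$ of modular forms of degree $g$, weight $k$ and arithmetic type $\rho$ has a Fourier--Jacobi expansion $\sum_m\phi_m\,e(m\tau_2)$ of cogenus $l$, where $m$ runs over positive semidefinite Hermitian $l\times l$ matrices over $E$.

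A \emph{symmetric Fourier--Jacobi series of length $N$} is a finite sum
\[
 \sum_{\Tr m\le N}\phi_m\,e(m\tau_2)
\]
of Jacobi forms that satisfies the $\GL_g(\cO_E)$-symmetry relations between those of its Fourier coefficients whose indices have trace at most $2N$. We write $\FM^{(g,l)}_{k,N}(\rho)$ for the space of such sums; precise definitions are given in Section~\ref{sec:prelim}. It is cut out of finitely many spaces of Jacobi forms by finitely many linear equations.

\begin{theorem}\label{thm:main}
Let $g\ge2$. There is a constant $C$, depending only on $E$ and $g$, such that for every cogenus $1\le l\le g-1$, every weight $k\ge0$, every arithmetic type $\rho$ and every $N\ge C(k+1)$, truncation of the Fourier--Jacobi expansion is an isomorphism
\[
 \M_k^{(g)}(\rho)\longrightarrow\FM^{(g,l)}_{k,N}(\rho).
\]
\end{theorem}

\begin{remark}
By Theorem~\ref{thm:main}, all long truncations of an infinite symmetric formal Fourier--Jacobi series come from one and the same modular form. So the series converges. This recovers the convergence theorems of \cite{Xia,Ra26} and, in integral weight, that of \cite{BR}. We do not use any of them. The main assertion of Theorem~\ref{thm:main} is surjectivity, since injectivity is a Sturm bound.
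\end{remark}

\begin{remark}
The order in $k$ cannot be lowered. The powers of a scalar cusp form show that, for some $c>0$ and infinitely many $k$, truncation is not injective for $N\le ck$. We do not determine the best value of $C$. Our proof uses compactness arguments and gives no explicit value.
\end{remark}

\subsection{Application: Relations between special cycles}
By Kudla's conjecture, now a theorem \cite{Liu,Ra26}, a linear relation between the Fourier coefficients of Hermitian modular forms gives a relation between special cycles $Z(T)$ on a unitary Shimura variety. We call such a relation modular. Section~\ref{sec:app} contains a precise form of the following statement.

\begin{theorem}\label{thm:appintro}
Consider a unitary Shimura variety attached to a Hermitian lattice of rank $k$, and let $N\ge C(k+1)$. Every modular relation between special cycles $Z(T)$ of codimension $g$ with $\Tr T\le N$ follows from $\GL_g(\cO_E)$-invariance and from relations between divisors on the special subvarieties of index $m\in\Herm_{g-1}(E)$ with $\Tr m\le N$. The constant $C$ is independent of the lattice and of the level.
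\end{theorem}

\subsection{Structure of the proof}
The proof has three parts.

In Section~\ref{sec:growth} we bound the Fourier coefficients of a symmetric series, uniformly in its length and with a loss that is only exponential in the weight. The idea of bounding coefficients recursively through a quantitative Sturm bound is due to Pollack \cite{Po24,Po26}; its qualitative ancestor is Aoki's vanishing argument \cite{Ao}. We obtain the necessary estimate for Jacobi forms from the ergodicity of a toral automorphism and the compactness of plurisubharmonic functions. The latter is a familiar tool in the study of zeros of sections \cite{SZ,Ru}. It follows that a series of length $N$ is modular up to an error $\exp(O(k)-cN)$ on compact sets.

In Section~\ref{sec:stab} we show that a function which is modular up to so small an error is close to a modular form. We treat all weights at once by a Hartogs argument on the cone over the Baily--Borel compactification. This is an instance of the pseudoconcavity of modular varieties, first exploited by Andreotti--Grauert \cite{AG}.

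In Section~\ref{sec:mod} we deduce the theorem for one particular type. We then pass to all types by pairing with forms of the dual type, an idea of Bruinier \cite{Br}. A vanishing theorem allows us to do so in a weight that does not depend on the type.

\section{Hermitian modular forms and truncated Fourier--Jacobi series}\label{sec:prelim}
This section fixes the notation, proves the generation lemma that we need for arbitrary class number, and defines symmetric series of finite length. Throughout the manuscript, all constants may depend on $E$ and $g$.

\subsection{Hermitian modular groups}
Put $\cO=\cO_E$, $E_\R=E\otimes_\Q\R$ and $E_\C=E\otimes_\Q\C$. The conjugate transpose $x^*$ of a matrix over $E$ is extended $\C$-linearly to matrices over $E_\C$. Above each real place of $F$ we choose one embedding $\sigma\colon E\to\C$, and we extend it $\C$-linearly to $E_\C$. For a square matrix $x$ over $E_\C$ we set
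\[
 \Tr x=\sum_\sigma\sigma(\operatorname{trace}x),\qquad
 \Nm x=\prod_\sigma\sigma(\det x),\qquad e(x)=\exp(2\pi i\Tr x).
\]
Let $\Gamma_g$ be the group of $\ga\in\GL_{2g}(\cO)$ with $\ga^*J\ga=J$, where $J=\begin{psm}0&1\\-1&0\end{psm}$. One may equally take for $\Gamma_g$ the subgroup of determinant one, as in \cite{Ra26}; all statements and proofs cover both choices. The subgroup $P$ of block upper triangular matrices is generated by the elements
\[
 \trans(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad s\in\Herm_g(\cO),\qquad
 \rot(u)=\begin{pmatrix}u&0\\0&u^{*-1}\end{pmatrix},
\]
where $u$ always denotes an element of $\GL_g(\cO)$ with $\rot(u)\in\Gamma_g$. For $h<g$ we embed $\Gamma_h$ in $\Gamma_g$ using the first $h$ hyperbolic planes. Note that $\SL_2(\cO_F)\subseteq\Gamma_1$.

The next lemma is of a classical kind, and \cite{Ra26} derives a version of it from $K$-theory. We include an elementary proof.

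\begin{lemma}\label{lem:gen}
The group $\Gamma_g$ is generated by $P$ and $\Gamma_1$.
\end{lemma}

\begin{proof}
We use induction on $g$ and may assume $g\ge2$. The subgroup $\Gamma'$ generated by $P$ and $\Gamma_1$ contains the copy of $\Gamma_1$ on each hyperbolic plane. Hence it contains $J$ and the lower triangular translations. Let $\begin{psm}a\\c\end{psm}$, with $a,c\in\cO^g$, be the first column of $\ga\in\Gamma_g$. Its entries generate $\cO$, and $a^*c=c^*a$. We simplify it by multiplying $\ga$ on the left by elements of $\Gamma'$.

We may assume $c_1\ne0$. Elementary matrices in $P$ add to $a_1$ any multiple of $a_j$ or $c_j$ with $j\ge2$. They fix $c_1$ and do not change the remaining entries modulo $c_1$. By the Chinese remainder theorem we can thus make $a_1$ prime to $c_1$. If $c_2=0$, we add $c_1a_2$ to $a_1$, which replaces $c_2$ by $-\bar c_1c_1$. So we may also assume $c_2\ne0$.

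Next, translations fix $c$ and replace $a_1$ by $a_1+\sum_js_jc_j$, for any $s_1\in\cO_F$ and $s_2,\dots,s_g\in\cO$. We claim that this can be made prime to $2c_2$. It suffices to make it a unit at the primes above one given prime $\mathfrak p$ of $F$. With $s_2=\dots=s_g=0$, each prime above $\mathfrak p$ excludes at most one class of $s_1$ modulo $\mathfrak p$. So we are done unless $\mathfrak p=\mathfrak P\bar{\mathfrak P}$ splits and two different classes are excluded. In that case $\bar a_1c_1-\bar c_1a_1\notin\mathfrak P$. Since $a^*c=c^*a$, some $c_j$ with $j\ge2$ is then prime to one of the two primes, say to $\mathfrak P$. We choose $s_1$ to suit $\bar{\mathfrak P}$, and then $s_j\in\bar{\mathfrak P}$ to suit $\mathfrak P$.

Now the primes dividing $a_1$ are odd and prime to $c_2$. Hence $a_2+sc_2$ is prime to $a_1$ for some $s\in\cO_F$, and after one more translation $a$ is unimodular. As $\cO$ is a Dedekind ring, some $u\in\SL_g(\cO)$ takes $a$ to the first basis vector $e_1$. Then $c_1\in\cO_F$, and a lower triangular translation makes $c=0$. Thus $\ga$ fixes $e_1$, and it acts on $e_1^\perp/\cO e_1$ by an element of $\Gamma_{g-1}$. By induction we may assume that this element is trivial, and then $\ga\in P$.
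\end{proof}

\subsection{Hermitian modular forms}
From now on $g\ge2$. The upper half space $\bH_g$ consists of the $\tau=x+iy$ with $x,y\in\Herm_g(E_\R)$ and $y>0$. We write $\nu$ for its complex dimension. For $\ga=\begin{psm}a&b\\c&d\end{psm}$ we put
\[
 \ga\tau=(a\tau+b)(c\tau+d)^{-1},\qquad j(\ga,\tau)=\Nm(c\tau+d),\qquad
 (f|_k\ga)(\tau)=j(\ga,\tau)^{-k}f(\ga\tau).
\]
An \emph{arithmetic type} is a finite-dimensional complex representation $(\rho,V(\rho))$ of $\Gamma_g$ with finite image. We fix an invariant Hermitian norm on $V(\rho)$. For $\Lambda\subseteq\Gamma_g$ of finite index, $\M_k(\Lambda,\rho)$ is the space of holomorphic $f\colon\bH_g\to V(\rho)$ with $f|_k\ga=\rho(\ga)f$ for all $\ga\in\Lambda$. We omit $\Lambda$ if it is $\Gamma_g$, and $\rho$ if it is trivial. By the Koecher principle,
\[
 f(\tau)=\sum_{T\in\Herm_g(E)_{\ge0}}c(f;T)\,e(T\tau).
\]
For $f\in\M_k(\rho)$, invariance under translations means that $c(f;T)$ lies in
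\[
 V_T=\{v\in V(\rho):\rho(\trans(s))v=e(Ts)v\text{ for all }s\}.
\]
This space is zero unless $T$ lies in a lattice that depends on $\rho$. Invariance under $\rot(u)$ is the symmetry relation
\begin{equation}\label{eq:sym}
 \rho(\rot(u))\,c(f;u^*Tu)=(\Nm u^*)^k\,c(f;T).
\end{equation}
Here $\Nm u^*$ is a root of unity, so the two coefficients have the same norm.

\subsection{Jacobi forms and symmetric series of finite length}\label{ssec:trunc}
Let $1\le l\le g-1$ and write $\tau=\begin{psm}\tau_1&z^*\\z&\tau_2\end{psm}$ and $T=\begin{psm}n&r\\r^*&m\end{psm}$, with $\tau_2$ and $m$ of size $l\times l$. The Jacobi group $\Gamma^{(g-l,l)}$ is generated by $\Gamma_{g-l}$, all translations, and the $\rot\begin{psm}1&0\\\lambda&1\end{psm}$ with $\lambda\in\mathrm{Mat}_{l,g-l}(\cO)$. A \emph{Jacobi form} of genus $g-l$, weight $k$, index $m$ and type $\rho$ is a series
\[
 \phi(\tau_1,z)=\sum_{n,r:\ T\ge0}c(\phi;n,r)\,e(n\tau_1+rz+z^*r^*)
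\]
that converges absolutely for all $\tau_1\in\bH_{g-l}$ and all $z$, such that $\phi(\tau_1,z)e(m\tau_2)$ transforms with weight $k$ and type $\rho$ under $\Gamma^{(g-l,l)}$.

For $N\ge0$ let
\[
 \cS_N=\{T\in\Herm_g(E)_{\ge0}:\ \Tr m\le N,\ \Tr T\le2N\}.
\]
This set contains all $T\ge0$ with $\Tr T\le N$. We define $\FM_{k,N}(\rho)=\FM^{(g,l)}_{k,N}(\rho)$ as the space of finite sums $f=\sum_{\Tr m\le N}\phi_m\,e(m\tau_2)$ of Jacobi forms of weight $k$ and type $\rho$ that satisfy \eqref{eq:sym} whenever $T$ and $u^*Tu$ both lie in $\cS_N$. We view $f$ as a holomorphic function on $\bH_g$, so that $c(f;T)=0$ if $\Tr m>N$. The truncation of $\Phi\in\M_k(\rho)$ is denoted by $[\Phi]_N\in\FM_{k,N}(\rho)$. We fix $l$ until the end of Section~\ref{sec:mod}.

We will use two simple facts. First, if $T_1,T_2\ge0$ and $T_1+T_2\in\cS_N$, then $T_1,T_2\in\cS_N$. Hence multiplication followed by truncation defines an associative product
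\[
 \FM_{k,N}(\rho)\times\FM_{k',N}(\rho')\longrightarrow\FM_{k+k',N}(\rho\otimes\rho'),
\]
compatible with $\Phi\mapsto[\Phi]_N$. Second, the terms of $f$ whose index $T$ has a given lower right block of size $g-1$ form a Jacobi form of genus $1$. Indeed, $\Gamma^{(1,g-1)}$ is contained in $\Gamma^{(g-l,l)}$ and commutes with the real translations in that block.

\section{Symmetric series have subexponential Fourier coefficients}\label{sec:growth}
Our goal in this section is Theorem~\ref{thm:growth}. The main step is Proposition~\ref{prop:key}, which says that a Jacobi form whose index is large compared with its weight is controlled by a short initial range of its coefficients.

\subsection{A maximum principle}
In this subsection and the next, Jacobi forms have genus $1$ and weight $k\ge0$. We write $\tau\in\bH_1$ instead of $\tau_1$, and $y$ for its imaginary part. For $x=(\lambda,\mu)\in(E_\R^{g-1})^2$ put
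\begin{equation}\label{eq:leaf}
\begin{split}
 \phi_x(\tau)&=\phi(\tau,\lambda\tau+\mu)\,e(\tau\lambda^*m\lambda)\\
 &=\sum_{n,r}c(\phi;n,r)\,e\big((n+r\lambda+\lambda^*r^*+\lambda^*m\lambda)\tau\big)\,e(r\mu+\mu^*r^*).
\end{split}
\end{equation}
We use $(\tau,x)$ as real coordinates on $\bH_1\times E_\C^{g-1}$, through $z=\lambda\tau+\mu$. By the elliptic transformation law, $\|\phi_x(\tau)\|$ depends only on the image of $x$ in the compact torus $\bT=(E_\R^{g-1}/\cO^{g-1})^2$. For $\ga=\begin{psm}a&b\\c&d\end{psm}\in\SL_2(\cO_F)$, the modular transformation law reads
\[
 \phi_x|_k\ga=e\big(ab\,\lambda^*m\lambda+bc\,(\lambda^*m\mu+\mu^*m\lambda)+cd\,\mu^*m\mu\big)\,\rho(\ga)\phi_{x\ga},
\]
where $x\ga=(a\lambda+c\mu,b\lambda+d\mu)$. Therefore
\begin{equation}\label{eq:inv}
 \|\phi_x(\ga\tau)\|=|j(\ga,\tau)|^k\,\|\phi_{x\ga}(\tau)\|.
\end{equation}
Set $M_\phi(\tau)=\max_{x\in\bT}\|\phi_x(\tau)\|$.

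\begin{lemma}\label{lem:max}
There is a compact set $K\subset\bH_1$ with the following property. For every compact $K'\subset\bH_1$ there is $c>0$ such that $\sup_{K'}M_\phi\le c^k\sup_KM_\phi$ for all Jacobi forms $\phi$ of any weight $k\ge0$, index and type.
\end{lemma}

\begin{proof}
By reduction theory \cite[Chapter~I]{vdG}, there are $y_0>0$ and finitely many $\alpha\in\SL_2(F)$ such that the open sets $\ga\alpha\{\Nm y>y_0\}$, for $\ga\in\SL_2(\cO_F)$, cover $\bH_1$. For $F=\Q$ we take $\alpha=1$. By \eqref{eq:inv}, the continuous function $M_\alpha=\max_x\|\phi_x|_k\alpha\|$ is invariant under the upper triangular subgroup of $\alpha^{-1}\SL_2(\cO_F)\alpha$. This subgroup contains a lattice of translations and acts cocompactly on the hypersurface $\Nm y=y_0$. So on that hypersurface $M_\alpha\le c_0^k\sup_KM_\phi$, for suitable $K$ and $c_0$ independent of $\phi$.

The same bound holds for $\Nm y>y_0$. If $F=\Q$, then $\phi_x$ is bounded on $y\ge y_0$ by \eqref{eq:leaf}, and the Phragm\'en--Lindel\"of principle applies. If $F\ne\Q$, every $y$ with $\Nm y>y_0$ lies on a segment of totally positive vectors with both ends on $\Nm y=y_0$. By periodicity, $\phi_x|_k\alpha$ is bounded on the tube over this segment, and the three lines theorem applies.

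Finally, $K'$ is covered by finitely many of the open sets above, and $M_\phi(\ga\alpha\tau)=|j(\ga\alpha,\tau)|^kM_\alpha(\tau)$.
\end{proof}

\subsection{Jacobi forms of large index}
We recall \cite[Theorem~4.1.9]{Ho}, in the plurisubharmonic case. Let $u_p$ be plurisubharmonic functions on a domain, uniformly bounded above on compact sets. Then either $u_p\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $u$. In the second case, $\limsup_p\sup_B(u_p-q)\le\sup_B(u-q)$ along this subsequence, for every compact $B$ and continuous $q$.

\begin{lemma}\label{lem:psh}
Let $\phi_p$ be a sequence of Jacobi forms of weights $k_p$ and indices $m_p$, with $\sup_KM_{\phi_p}=1$. Let $t_p>0$ satisfy $\Tr m_p\le t_p$ and $k_p/t_p\to0$. Then there is no nonempty open set $U\subseteq\bH_1\times E_\C^{g-1}$ on which $\|\phi_p\|\le\exp(-\delta t_p)$ for a fixed $\delta>0$ and all large $p$.
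\end{lemma}

\begin{proof}
Passing to a subsequence, we assume that $m_p/t_p$ tends to some $m_\infty\ge0$. Put $q_m=2\pi\Tr(y\lambda^*m\lambda)$. The functions $u_p=t_p^{-1}\log\|\phi_p\|$ are plurisubharmonic, and
\[
 v_p:=u_p-q_{m_p}/t_p=t_p^{-1}\log\|(\phi_p)_x(\tau)\|.
\]
By Lemma~\ref{lem:max}, $v_p\le o(1)$ on compact sets. Also $v_p$ has maximum $0$ on $K\times\bT$. So we may assume $u_p\to u$ in $L^1_{\rm loc}$, with $u$ plurisubharmonic. Put $v=u-q_{m_\infty}$.

The value of $v$ at any point is its essential upper limit there. Therefore the following properties, which hold almost everywhere in the limit, hold everywhere: $v\le0$, the function $v$ descends to $\bH_1\times\bT$, and
\[
 v(\ga\tau,x)=v(\tau,x\ga)\qquad\text{for }\ga\in\SL_2(\cO_F).
\]
The last one uses \eqref{eq:inv} and $k_p/t_p\to0$. Moreover $\sup v=0$, by the inequality recalled before the lemma. We show that $v$ is constant.

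For fixed $x$, the point $(\tau,\lambda\tau+\mu)$ depends holomorphically on $\tau$ and $q_{m_\infty}$ is linear in $y$. Hence $v(\cdot,x)$ is plurisubharmonic or identically $-\infty$. It follows that
\[
 I_a(\tau)=\int_\bT\exp(av(\tau,x))\,dx,\qquad a=1,2,
\]
are bounded plurisubharmonic functions, invariant under $\SL_2(\cO_F)$. They descend to a smooth quasi-projective Hilbert modular variety and extend to a smooth compactification of it, so they are constant.

Let $B\Subset\bH_1$ be a ball with center $\tau_0$. For every $x$, the mean of $\exp(av(\cdot,x))$ over $B$ is at least $\exp(av(\tau_0,x))$. Both sides have the same integral over $\bT$, so they are equal for almost all $x$. Comparing $a=1$ with $a=2$, we see that $\exp(v(\cdot,x))$ has variance zero on $B$ for almost all $x$. Hence $v$ agrees almost everywhere with a function of $x$ alone. This function is invariant under $\begin{psm}2&1\\1&1\end{psm}$, which acts ergodically on $\bT$ because no eigenvalue is a root of unity. So $v$ is constant almost everywhere, hence everywhere, and $v=0$.

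We conclude that $u=q_{m_\infty}\ge0$. A set $U$ as in the statement would give $u\le-\delta$ on $U$.
\end{proof}

\begin{proposition}\label{prop:key}
Fix $\rho$ and $0<\eps<1$. There is a constant $C(\rho,\eps)>0$ such that
\begin{equation}\label{eq:key}
 \max_{\Tr n\le t}\|c(\phi;n,r)\|\le\exp(\eps t)\max_{\Tr n\le\eps t}\|c(\phi;n,r)\|
\end{equation}
for every Jacobi form $\phi$ of weight $k$, index $m$ and type $\rho$, and every $t$ with $t\ge\Tr m$ and $t\ge C(\rho,\eps)(k+1)$. If the right hand side vanishes, then $\phi=0$.
\end{proposition}

\begin{proof}
The last claim follows by applying \eqref{eq:key} to $t,t/\eps,t/\eps^2,\dots$. Suppose that the first claim is false. Then \eqref{eq:key} fails for a sequence $\phi_p,k_p,m_p,t_p$ with $(k_p+1)/t_p\to0$. We normalize $\sup_KM_{\phi_p}=1$.

Take $\lambda=0$ and $y=\eps/4\pi$ in \eqref{eq:leaf}. Fourier inversion and Lemma~\ref{lem:max} give
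\[
 \|c(\phi_p;n,r)\|\le c^{k_p}\exp(\tfrac\eps2\Tr n)
\]
for all $n$ and $r$, with $c$ independent of $p$. Since \eqref{eq:key} fails, it follows that
\[
 \|c(\phi_p;n,r)\|\le c^{k_p}\exp(-\tfrac\eps2t_p)\qquad\text{if }\Tr n\le\eps t_p.
\]
Evaluating $T\ge0$ on the vector $\begin{psm}1\\2\lambda\end{psm}$ gives $n+r\lambda+\lambda^*r^*\ge n/2-2\lambda^*m_p\lambda$. Let $U$ be the open set on which all components of $y$ lie in $(1,2)$ and $\lambda$ lies in a sufficiently small ball around $0$, depending only on $\eps$. On $U$ we have
\[
 |e(n\tau+rz+z^*r^*)|\le\exp(-\pi\Tr n+\tfrac\eps4t_p).
\]
The indices $T$ lie in a fixed lattice, so there are $O((s+t_p)^\nu)$ terms with $\Tr n\le s$. Summing separately over $\Tr n\le\eps t_p$ and $\Tr n>\eps t_p$, we find $\|\phi_p\|\ll t_p^\nu c^{k_p}\exp(-\eps t_p/4)$ on $U$. This contradicts Lemma~\ref{lem:psh}.
\end{proof}

\subsection{Growth and vanishing}
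\begin{lemma}\label{lem:sort}
Let $f\in\FM_{k,N}(\rho)$ and $c(f;T)\ne0$. There is a permutation matrix $u$ such that $T'=u^*Tu$ satisfies $\|c(f;T')\|=\|c(f;T)\|$, and the lower right block of $T'$ of size $g-1$ has trace at most $(1-\frac1{2g})\Tr T$.
\end{lemma}

\begin{proof}
If $\Tr T\le2N$, sort the diagonal entries of $T$ by decreasing trace. This does not increase the trace of the lower right block of size $l$. So $T,T'\in\cS_N$, and \eqref{eq:sym} applies. If $\Tr T>2N$, the first $g-l$ diagonal entries carry more than half of the trace. We sort only these, and use the invariance of $f$ under $\Gamma_{g-l}$.
\end{proof}

\begin{theorem}\label{thm:growth}
Fix $\rho$, put $C_1=C(\rho,\frac1{4g})$, and define
\[
 \cN(f)=\max_{\Tr T\le C_1(k+1)}\|c(f;T)\|.
\]
For every $\eps>0$ there is $c_\eps>0$, independent of $k\ge0$ and $N$, such that
\[
 \|c(f;T)\|\le c_\eps^{k+1}\exp(\eps\Tr T)\,\cN(f)
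\]
for all $T$ and all $f$ in $\FM_{k,N}(\rho)$ or in $\M_k(\rho)$. In particular, these spaces are finite-dimensional and $\cN$ is a norm on them.
\end{theorem}

\begin{proof}
It suffices to treat $f\in\FM_{k,N}(\rho)$, as $N$ is arbitrary. Let $B(t)=\max_{\Tr T\le t}\|c(f;T)\|$ and $0<\delta\le\frac1{4g}$. Apply Proposition~\ref{prop:key} to the Jacobi form of genus $1$ that contains the coefficient $c(f;T')$ of Lemma~\ref{lem:sort}. This gives
\[
 B(t)\le\exp(\delta t)\,B\big((1-\tfrac1{4g})t\big)\qquad\text{for }t\ge C(\rho,\delta)(k+1).
\]
By iteration, $B(t)\le\exp(4g\delta t)\,B(C(\rho,\delta)(k+1))$ for all $t\ge0$. The case $\delta=\frac1{4g}$ says that $B(t)\le\exp(t)\cN(f)$. We use it to bound $B(C(\rho,\delta)(k+1))$ for a $\delta$ with $4g\delta\le\eps$.
\end{proof}

The vanishing statement contained in Theorem~\ref{thm:growth} can be made independent of the type by taking norms, as in \cite{BR,Xia}.

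\begin{proposition}\label{prop:van}
There is a constant $C_0$, independent of $\rho$, $k\ge0$ and $N$, such that an element $f$ of $\FM_{k,N}(\rho)$ or of $\M_k(\rho)$ is zero if $c(f;T)=0$ for all $T$ with $\Tr T\le C_0(k+1)$.
\end{proposition}

\begin{proof}
Let $C_0$ be the constant of Proposition~\ref{prop:key} for the trivial type and $\eps=\frac1{4g}$. Again we may assume $f\in\FM_{k,N}(\rho)$. Suppose that $f\ne0$, and let $t>C_0(k+1)$ be the least trace of an index in its support. By Lemma~\ref{lem:sort}, $f$ contains a nonzero Jacobi form $\phi$ of genus $1$ whose index satisfies $\Tr m\le(1-\frac1{2g})t$. By the choice of $t$, its coefficients with $\Tr n\le t/4g$ vanish.

Choose a linear form $\ell$ with $\ell\circ\phi\ne0$. Let $H=\rho(\Gamma^{(1,g-1)})$, and let $h$ be its order. The product of the functions $\ell\circ A\circ\phi$ over $A\in H$ is a scalar Jacobi form of weight $hk$ and index $hm$. It is nonzero, since each factor is a transform of $\ell\circ\phi$ under the Jacobi group. Its coefficients with $\Tr n\le ht/4g$ vanish. As $ht\ge C_0(hk+1)$, this contradicts Proposition~\ref{prop:key}.
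\end{proof}

\section{Almost modular functions are close to modular forms}\label{sec:stab}
In this section we prove Theorem~\ref{thm:stab}. We fix, for the rest of the manuscript, a neat normal subgroup $\Lambda\subset\Gamma_g$ of finite index. Given integers $k_p\ge1$, we call a sequence of functions $f_p$ \emph{negligible} on an open set if $\|f_p\|^{1/k_p}\to0$ locally uniformly there. When no set is named, we mean $\bH_g$. Negligible sequences are stable under sums, under multiplication by $c^{k_p}$, and under $|_{k_p}\ga$ for fixed $\ga$.

\subsection{The cone over the modular variety}
Let $X^*$ be the Baily--Borel compactification \cite{BB} of the manifold $X=\Lambda\backslash\bH_g$. It is a normal projective variety of dimension $\nu$, and its boundary has codimension at least $g\ge2$. As $\Lambda$ is neat, the line bundle $L$ of modular forms of weight one extends to an ample line bundle on $X^*$. Thus $R=\bigoplus_{k\ge0}\M_k(\Lambda)$ is a finitely generated normal domain. Let $Y$ be the complex space attached to $\operatorname{Spec}R$. The complement in $Y$ of the closed cone over the boundary is the manifold
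\[
 Y^\circ=\Lambda\backslash(\bH_g\times\C^\times),\qquad\ga(\tau,\xi)=(\ga\tau,j(\ga,\tau)^{-1}\xi).
\]
On it, a form $\Phi$ of weight $k$ becomes the function $\xi^k\Phi(\tau)$.

Choose general sections $x_0,\dots,x_\nu$ of a very ample power of $L$. They have no common zero on $X^*$, and $x_2,\dots,x_\nu$ have no common zero on the boundary. They define a finite map $\pi\colon Y\to\C^{\nu+1}$. Since $R$ is normal, it is a reflexive module over $\C[x_0,\dots,x_\nu]$. Dualizing a presentation of its dual and passing to analytic sheaves, we obtain an exact sequence
\begin{equation}\label{eq:seq}
 0\longrightarrow\pi_*\cO_Y\overset{\alpha}{\longrightarrow}\cO_{\C^{\nu+1}}^{\,a}\overset{\beta}{\longrightarrow}\cO_{\C^{\nu+1}}^{\,b}.
\end{equation}
Consider the Stein domains
\begin{gather*}
 \Omega=\{|x_0|,|x_1|<2,\ |x_2|,\dots,|x_\nu|<\delta\},\\
 \Omega_0=\Omega\cap\{|x_0|>1\},\qquad\Omega_1=\Omega\cap\{|x_1|>1\},
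\end{gather*}
and their preimages $Q,Q_0,Q_1$ under $\pi$. These preimages are Stein and stable under the circle action on $Y$. We take $\delta>0$ so small that $Q_0$ and $Q_1$ lie in $Y^\circ$.

\subsection{An approximate Hartogs argument}
We use the following standard facts; see \cite[Chapter~V]{GR}. The sections of a coherent analytic sheaf form a Fr\'echet space, whose topology for the sheaves in \eqref{eq:seq} is that of locally uniform convergence. Sheaf homomorphisms induce continuous maps, which have closed image over a Stein open set. By the open mapping theorem, a sequence that tends to zero in the closed image of a continuous linear map of Fr\'echet spaces lifts to a sequence that tends to zero.

\begin{theorem}\label{thm:stab}
Let $k_p\ge1$, and let $f_p\colon\bH_g\to\C$ be holomorphic functions such that $f_p|_{k_p}\ga-f_p$ is negligible for every $\ga\in\Lambda$. Then there are $\Phi_p\in\M_{k_p}(\Lambda)$ such that $f_p-\Phi_p$ is negligible on some nonempty open set.
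\end{theorem}

\begin{proof}
By a diagonal argument, choose $r_p\to\infty$ so slowly that $r_p^{k_p}(f_p|_{k_p}\ga-f_p)$ is still negligible for every $\ga$. Put $\hat f_p(\tau,\xi)=(r_p\xi)^{k_p}f_p(\tau)$. Then $\hat f_p\circ\ga-\hat f_p\to0$ on $\bH_g\times\C^\times$. Here and below, convergence is locally uniform.

\emph{Step 1: invariant functions on $Q_0$ and $Q_1$.} Let $\chi$ be a smooth function on $\bH_g$ such that the sum $\sum_{\ga\in\Lambda}\chi\circ\ga$ is locally finite and equal to $1$. Then $w_p=\sum_\ga(\chi\hat f_p)\circ\ga$ is a smooth function on $Y^\circ$. The difference
\[
 w_p-\hat f_p=\sum_\ga(\chi\circ\ga)(\hat f_p\circ\ga-\hat f_p)
\]
tends to zero with all its derivatives, and hence so does $\bar\partial w_p$. On a Stein manifold, $\bar\partial$ maps the smooth functions onto the closed $(0,1)$-forms. So there are holomorphic functions $s_{0,p}$ on $Q_0$ and $s_{1,p}$ on $Q_1$ with $s_{0,p}-w_p\to0$ and $s_{1,p}-w_p\to0$. In particular, $\alpha(s_{0,p})-\alpha(s_{1,p})\to0$ on $\Omega_0\cap\Omega_1$.

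\emph{Step 2: extension to $\Omega$.} Split the Laurent expansion in $x_0$ as $\alpha(s_{0,p})=v_p^++v_p^-$, where $v_p^-$ collects the negative powers. Then $v_p^+$ is holomorphic on $\Omega$. Since $\alpha(s_{1,p})$ has no negative powers of $x_0$, Step~1 shows that $v_p^-\to0$ on $\Omega_0\cap\Omega_1$. By the maximum principle in $x_1$, we get $v_p^-\to0$ on $\Omega_0$.

\emph{Step 3: extension to $Q$.} On $\Omega_0$ we have $\beta(v_p^+)=-\beta(v_p^-)\to0$. By the maximum principle in $x_0$, it follows that $\beta(v_p^+)\to0$ on $\Omega$. Since $\beta$ has closed image over $\Omega$, there are $v_p'\to0$ on $\Omega$ with $\beta(v_p')=\beta(v_p^+)$. By \eqref{eq:seq}, $v_p^+-v_p'=\alpha(s_p)$ for a holomorphic function $s_p$ on $Q$. On $\Omega_0$ we have $\alpha(s_{0,p}-s_p)=v_p^-+v_p'\to0$. As $\alpha$ is injective with closed image, $s_{0,p}-s_p\to0$ on $Q_0$. Therefore $\hat f_p-s_p\to0$ on the preimage $\tilde Q_0$ of $Q_0$ in $\bH_g\times\C^\times$.

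\emph{Step 4: the homogeneous part.} For every $\tau\in\bH_g$, the function $s_p(\tau,\cdot)$ is holomorphic on a disc around $\xi=0$. Write its Taylor term of degree $k_p$ as $(r_p\xi)^{k_p}\Phi_p(\tau)$. Then $\Phi_p$ is holomorphic on $\bH_g$, and it lies in $\M_{k_p}(\Lambda)$ because $s_p$ is $\Lambda$-invariant. This term is obtained by integrating over the circle action, which preserves $\tilde Q_0$. Hence $(r_p\xi)^{k_p}(f_p-\Phi_p)\to0$ on $\tilde Q_0$. Choose a nonempty open set $U$ and a number $\xi_0$ with $U\times\{\xi_0\}\subset\tilde Q_0$. Since $r_p\to\infty$, the sequence $f_p-\Phi_p$ is negligible on $U$.
\end{proof}

\section{Modularity of symmetric series of linear length}\label{sec:mod}
We now prove Theorem~\ref{thm:main}, first for one type and then for all types at once. Let $\rho_0$ be the representation of $\Gamma_g$ by right translation on the algebra of functions on $\Lambda\backslash\Gamma_g$. For every type $\rho$ there is an isomorphism
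\[
 \M_k(\Lambda,\rho)\longrightarrow\M_k(\rho\otimes\rho_0),\qquad
 \Phi\longmapsto\tilde\Phi=\big(\rho(\ga)^{-1}\Phi|_k\ga\big)_{\ga\in\Lambda\backslash\Gamma_g}.
\]
It is compatible with products, which we take componentwise in $\rho_0$.

\subsection{The case of a fixed type}
\begin{proposition}\label{prop:base}
There is a constant $C_2$ such that truncation $\M_k(\rho_0)\to\FM_{k,N}(\rho_0)$ is surjective for all $k\ge1$ and $N\ge C_2k$.
\end{proposition}

\begin{proof}
Suppose that surjectivity fails for a sequence $k_p,N_p$ with $N_p/k_p\to\infty$. We may assume $N_p\ge C_1(k_p+1)$, so that truncation preserves the norm $\cN$. We first establish two facts about an arbitrary sequence $f_p\in\FM_{k_p,N_p}(\rho_0)$ with $\cN(f_p)=1$. Let $f_p^1$ denote the component of $f_p$ at the trivial coset.

(a) \emph{For every $\ga\in\Gamma_g$, the sequence $f_p|_{k_p}\ga-\rho_0(\ga)f_p$ is negligible.} The elements $\ga$ with this property form a group. For translations and for $\ga\in\Gamma_1$ the difference is zero. For $\ga=\rot(u)$, its Fourier coefficient at $u^*Tu$ vanishes if both $T$ and $u^*Tu$ have trace at most $N_p$. These two traces are comparable up to a factor depending only on $u$. So by Theorem~\ref{thm:growth}, with $\eps$ small, the difference is at most $c^{k_p}\exp(-\delta N_p)$ on any given compact set, with $c,\delta>0$ independent of $p$. Now (a) follows from Lemma~\ref{lem:gen}.

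(b) \emph{The sequence $f_p^1$ is not negligible on any nonempty open set.} By Theorem~\ref{thm:growth}, the functions $k_p^{-1}\log|f_p^1|$ are uniformly bounded above on compact sets. If they tend to $-\infty$ on an open set, no subsequence converges in $L^1_{\rm loc}$, so they tend to $-\infty$ locally uniformly on $\bH_g$. Then $f_p^1$ is negligible, and by (a) so are all components of $f_p$. Fourier inversion on $y=1$ now gives $\cN(f_p)\to0$, a contradiction.

Since surjectivity fails, we can choose $f_p$ with $\cN(f_p)=1$ whose distance from the image of $\M_{k_p}(\rho_0)$ is $1$. By (a) and Theorem~\ref{thm:stab}, there are $\Phi_p\in\M_{k_p}(\Lambda)$ such that $f_p^1-\Phi_p$ is negligible on a nonempty open set $U$. Put $h_p=f_p-[\tilde\Phi_p]_{N_p}$. Then $\cN(h_p)\ge1$, and so $\cN(\tilde\Phi_p)\le2\cN(h_p)$. By Theorem~\ref{thm:growth}, the tail $(\tilde\Phi_p-[\tilde\Phi_p]_{N_p})/\cN(h_p)$ is negligible. Hence $h_p^1/\cN(h_p)$ is negligible on $U$. This contradicts (b) for the sequence $h_p/\cN(h_p)$.
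\end{proof}

\subsection{A factorization of the identity}
We write $\mathrm{id}\in V(\rho)\otimes V(\rho)^\vee$ for the invariant tensor that represents the identity map.

\begin{lemma}\label{lem:id}
There are an integer $b\ge1$ and a finite set $\mathcal D$ of nonzero forms in $\M_{2b}(\Lambda)$, without common zero on $\bH_g$, with the following property. For every arithmetic type $\rho$ and every $\Delta\in\mathcal D$, there are finitely many $h_i\in\M_b(\Lambda,\rho)$ and $h_i^\vee\in\M_b(\Lambda,\rho^\vee)$ such that
\[
 \Delta\cdot\mathrm{id}=\sum_ih_i\otimes h_i^\vee.
\]
\end{lemma}

\begin{proof}
Let $\bar X\to X^*$ be a projective resolution that is an isomorphism over $X$ and whose boundary has simple normal crossings. Let $\omega$ be its canonical bundle and $A$ a very ample line bundle on it. Choose a resolution $\dots\to\mathcal E_1\to\mathcal E_0\to\mathcal I\to0$ of the ideal sheaf of the diagonal in $\bar X\times\bar X$, where $\mathcal E_q$ is a finite sum of copies of $(A\boxtimes A)^{-a_q}$. Fix $a>\max(a_0,\dots,a_{2\nu})$ such that $B=\omega\otimes A^a$ is globally generated. Since $L$ is ample on $X^*$, for some $b\ge1$ there are finitely many nonzero sections $\eta$ of $L^b\otimes B^{-1}$ over $X$ without common zero. Let $\mathcal D$ consist of the forms $(s\eta)^2$, where $s$ runs through a basis of $H^0(\bar X,B)$. None of these choices involves a type.

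A type $\rho$ defines a unitary local system on $X$ with finite monodromy. Let $\cK_\rho$ be the sheaf on $\bar X$ of those holomorphic $\nu$-forms on $X$, with values in this local system, that are locally square integrable on $\bar X$. Near a boundary point, take coordinates $z$ in which the boundary is a union of coordinate hyperplanes, and an orthonormal basis $v_i$ of eigenvectors for the local monodromy. Then $\cK_\rho$ is free with basis $z^{\alpha_i}v_i\,dz$, where $\alpha_i\in(-1,0]^\nu$ is the exponent that makes $z^{\alpha_i}v_i$ single valued. If $\alpha_i^\vee$ is the exponent of the dual basis vector $v_i^\vee$, then the entries of $\alpha_i+\alpha_i^\vee$ are $0$ or $-1$. Hence $s^2\cdot\mathrm{id}=s^2\sum_iv_i\otimes v_i^\vee$ is a global section of $\cK_\rho\otimes\cK_{\rho^\vee}\otimes A^{2a}$.

Let $\psi\colon\bar X'\to\bar X$ extend the finite Galois cover of $X$ that trivializes the local system, with $\bar X'$ smooth and projective. The sheaf $\psi_*\omega_{\bar X'}$ consists of the locally square integrable holomorphic $\nu$-forms on this cover. So $\cK_\rho$ is the sheaf of Galois invariants in $\psi_*\omega_{\bar X'}\otimes V(\rho)$, which is a direct summand. By \cite[Theorem~2.1]{Ko}, the tensor product of $\psi_*\omega_{\bar X'}$ with an ample line bundle has no higher cohomology. Therefore
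\[
 H^q(\bar X,\cK_\rho\otimes A^{a'})=0\qquad\text{for all }q>0,\ a'>0\text{ and all }\rho.
\]
Tensor the resolution of $\mathcal I$ with the locally free sheaf $\mathcal G=(\cK_\rho\otimes A^a)\boxtimes(\cK_{\rho^\vee}\otimes A^a)$. By the K\"unneth formula, $\mathcal E_q\otimes\mathcal G$ has no higher cohomology for $q\le2\nu$. It follows that $H^1(\mathcal I\otimes\mathcal G)=0$. Hence restriction to the diagonal
\[
 H^0(\cK_\rho\otimes A^a)\otimes H^0(\cK_{\rho^\vee}\otimes A^a)\longrightarrow H^0(\cK_\rho\otimes\cK_{\rho^\vee}\otimes A^{2a})
\]
is surjective. Write $s^2\cdot\mathrm{id}=\sum_is_i\otimes s_i^\vee$ accordingly, and put $h_i=\eta s_i$ and $h_i^\vee=\eta s_i^\vee$.
\end{proof}

\subsection{Arbitrary types}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define the order of a nonzero Fourier series to be the least trace of an index in its support. Let $t_0$ be the largest order of the finitely many forms $\Delta|_{2b}\ga$ with $\Delta\in\mathcal D$ and $\ga\in\Gamma_g$. Choose $C$ such that $N\ge C(k+1)$ implies, for every cogenus,
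\[
 N\ge C_2(k+b)\qquad\text{and}\qquad N\ge C_0(k+4b+1)+t_0.
\]
This constant depends only on $E$ and $g$. Injectivity follows from Proposition~\ref{prop:van}.

Let $f\in\FM_{k,N}(\rho)$ and $\Delta\in\mathcal D$, and take $h_i,h_i^\vee$ as in Lemma~\ref{lem:id}. The truncated product $\langle\tilde h_i^\vee,f\rangle$ lies in $\FM_{k+b,N}(\rho_0)$. By Proposition~\ref{prop:base}, it equals $[\tilde\Phi_i]_N$ for some $\Phi_i\in\M_{k+b}(\Lambda)$. Put $\Phi_\Delta=\sum_i\Phi_ih_i\in\M_{k+2b}(\Lambda,\rho)$. With truncated products, we have
\begin{equation}\label{eq:times}
 \tilde\Delta f=\sum_i\tilde h_i\,\langle\tilde h_i^\vee,f\rangle=[\tilde\Phi_\Delta]_N.
\end{equation}
For $\Delta,\Delta'\in\mathcal D$, the modular form $\tilde\Delta'\tilde\Phi_\Delta-\tilde\Delta\tilde\Phi_{\Delta'}$ of weight $k+4b$ therefore has truncation zero. By Proposition~\ref{prop:van} it vanishes. So $\Phi=\Phi_\Delta/\Delta$ does not depend on $\Delta$. Since $\mathcal D$ has no common zero, $\Phi$ is holomorphic and lies in $\M_k(\Lambda,\rho)$.

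Consider $f'=[\tilde\Phi]_N-f\otimes1\in\FM_{k,N}(\rho\otimes\rho_0)$. By \eqref{eq:times}, the product $\tilde\Delta f'$ has no terms with $\Tr T\le N$. Orders add under multiplication by a scalar series, since the group ring of a lattice is a domain. Applying this to each component, we see that $f'$ has no terms with $\Tr T\le N-t_0$. Proposition~\ref{prop:van} gives $f'=0$. Finally, the average of the components of $\tilde\Phi$ over $\Lambda\backslash\Gamma_g$ is an element of $\M_k(\rho)$ whose truncation is $f$.
\end{proof}

\section{Application: Relations between Fourier coefficients and between special cycles}\label{sec:app}
In this section we dualize Theorem~\ref{thm:main} in cogenus $l=g-1$ and read the result in terms of special cycles. Let
\[
 W_N=\bigoplus_{T\in\cS_N}V_T
\]
be the space of possible Fourier coefficients with indices in $\cS_N$. The indices $T$ that belong to a given character of the translation group form a coset of a lattice independent of $\rho$. Hence $\dim W_N\ll N^\nu\dim V(\rho)$ for $N\ge1$.

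A linear form on $W_N$ is a \emph{modular relation} if it vanishes on the coefficients of every form in $\M_k(\rho)$. There are two evident kinds. A \emph{symmetry relation} is obtained by applying a linear form on $V(\rho)$ to \eqref{eq:sym}, with $T,u^*Tu\in\cS_N$. A \emph{Jacobi relation of index $m$} involves only indices $T$ with lower right block $m$, and holds for all Jacobi forms of genus $1$, weight $k$, index $m$ and type $\rho$.

\begin{theorem}\label{thm:rel}
Let $N\ge C(k+1)$. The modular relations on $W_N$ are spanned by the symmetry relations and the Jacobi relations of indices $m$ with $\Tr m\le N$.
\end{theorem}

\begin{proof}
A vector in $W_N$ that satisfies all Jacobi relations consists of coefficients of Jacobi forms $\phi_m$ with $\Tr m\le N$. If it also satisfies the symmetry relations, then $\sum_m\phi_m\,e(m\tau_2)$ lies in $\FM^{(g,g-1)}_{k,N}(\rho)$. By Theorem~\ref{thm:main}, the vector then comes from a modular form. So the two kinds of relations cut out exactly the image of $\M_k(\rho)$ in $W_N$, and the claim follows by taking annihilators.
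\end{proof}

In particular, $\M_k(\rho)$ is the solution space of a linear system in $O((k+1)^\nu\dim V(\rho))$ unknowns, whose only automorphic input consists of Jacobi forms of genus $1$.

\begin{proof}[Proof of Theorem~\ref{thm:appintro}]
Let $E$ be a CM field, and consider a Hermitian lattice of rank $k$ that has signature $(k-1,1)$ at one place and is positive definite at the others. The generating series of special cycles of codimension $g$ on the associated Shimura variety is a modular form of weight $k$ for a Weil representation $\rho$, with values in the Chow group \cite[Theorem~A]{Ra26}. The symmetry relations hold for the cycles by their $\GL_g(\cO_E)$-invariance. By the argument of Zhang and Liu \cite{Zh,Liu}, recalled in \cite{Ra26}, the Fourier--Jacobi coefficient of index $m$ is a finite sum of Jacobi forms. Each is the product of a theta series with the push-forward of the generating series of divisors on a special subvariety of index $m$, multiplied by a power of the tautological class if $m$ is singular. So the Jacobi relations of index $m$ follow from relations between divisors on these subvarieties. Now apply Theorem~\ref{thm:rel}, whose constant does not depend on $\rho$.
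\end{proof}

\end{document}
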